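# Private All-Pairs Distances with Stretch $1+\eta$ and Polylogarithmic Additive Error

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the differentially private release of all shortest-path distances in a public undirected graph with private edge weights. Bodwin et al. (ICALP '24) proved that purely additive error must be $\tilde\Omega(n^{1/4})$ on graphs with $n$ vertices. Ghazi, Kumar, Manurangsi, and Nelson asked whether the additive error can be reduced to $n^{o(1)}$ when multiplicative error is allowed. We show that it can be made *polylogarithmic*, for any constant multiplicative factor greater than one. Our algorithm has stretch $1+\eta$ and additive error $(\log n)^{O(\log(1/\eta))}/\varepsilon$. It satisfies pure differential privacy, runs in polynomial time, and needs no bound on the weights. It parallels the use of multiplicative error by Aamand, Chen, and Silwal to avoid additive lower bounds for private turnstile streams.

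## 1 Introduction

In Sealfon's model of private distance release [Sea16], the topology of a graph is public and its edge weights are sensitive. The standard example is a road network whose travel times depend on the locations of individual drivers. The task is to publish an estimate of the distance between every two vertices.

Polynomial additive error is unavoidable for this task. The lower bound is $\tilde\Omega(n^{1/4})$ [BDG+24], and the best upper bound for general graphs is $n^{1/3+o(1)}$ [FLZ26]. Multiplicative error has so far helped little. With stretch $2k-1$, the known additive error exceeds $n^{1/2}$ under pure differential privacy (DP) and $n^{1/3}$ under approximate DP, however large $k$ is [GKMN22, CGK+23]. The authors of [GKMN22] left open whether any multiplicative approximation permits additive error $n^{o(1)}$.

Our starting point is the work of Aamand, Chen, and Silwal [ACS26] on counting distinct elements in turnstile streams. They observe that the hard instances for additive error have answers much larger than that error. They then obtain polylogarithmic mixed error by hashing the domain at geometrically spaced rates and trusting only the counters that exceed the noise. Their observation also applies to distances, although there are no evident counters to read, since even the shortest paths are private.

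We nevertheless show that **any constant stretch above one reduces the additive error of private distances from polynomial to polylogarithmic**.

### 1.1 Our Results

Let $G=(V,E)$ be a connected undirected graph with $n\ge4$ vertices and weights $w\in\mathbb R_{\ge0}^E$. Write $d$ for its shortest-path distance. Two weight vectors are neighbors if $\|w-w'\|_1\le1$.

**Definition 1.1 (Stretch and Additive Error).** A table $\hat d$ has error $(\alpha,\beta)$ if, for all $s,t\in V$,
$$d(s,t)\le \hat d(s,t)\le \alpha\, d(s,t)+\beta .$$

**Theorem 1.2.** Let $0<\varepsilon\le1$ and $0<\eta\le1/2$. There is a polynomial-time $\varepsilon$-DP algorithm whose output, with probability $1-1/\mathrm{poly}(n)$, has error $(1+\eta,\beta)$ for
$$\beta=\frac{(\log n)^{O(\log(1/\eta))}}{\varepsilon}.$$

The constant in the exponent is absolute. It is very large, and we have not optimized it.

**Remark 1.3 (Both kinds of error are needed).** Stretch one is ruled out by [BDG+24]. For any stretch, pure DP requires $\beta\ge\ln((n-1)/2)/\varepsilon-1$. Indeed, take a star with one edge of weight $\lfloor\beta\rfloor+1$ and all others of weight zero. An accurate output identifies that edge. If the algorithm succeeds with probability $1/2$, then on the all-zero input each of these $n-1$ disjoint outcomes has probability at least $e^{-\varepsilon(\beta+1)}/2$.

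| Source | Error | Privacy | Notes |
|---|---|---|---|
| [Sea16] | $(1,\tilde O(n))$ | Pure | |
| [CGK+23] | $(1,\tilde O(n^{2/3}))$ | Pure | |
| [CGK+23, FLL22] | $(1,\tilde O(n^{1/2}))$ | Approximate | |
| [FLZ26] | $(1,n^{1/3+o(1)})$ | Approximate | Neighbors differ in one edge |
| [BDG+24] | $(1,\tilde\Omega(n^{1/4}))$ | Approximate | Lower bound |
| [GKMN22] | $(2k-1,\tilde O_k(n^{(k+1)/(2k+1)}))$ | Pure | |
| [GKMN22] | $(2k-1,\tilde O_k(n^{(k+1)/(3k+1)}))$ | Approximate | |
| Theorem 1.2 | $(1+\eta,\mathrm{polylog}(n))$ | Pure | Any constant $\eta>0$ |

*Table 1: Private all-pairs distances in general graphs. Dependence on the privacy parameters is omitted.*

**Other distance problems.** One release also approximates the Steiner tree value of every terminal set $X$ with error $(1+\eta,2|X|\beta)$. This is because an optimal tree splits into at most $2|X|$ paths at its terminals and branching vertices. Similarly, every $p$-median value with client set $X$ is approximated with error $(1+\eta,|X|\beta)$. Purely additive polynomial bounds for these problems appear in [FLZ26].

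**Techniques.** We use geometric subsampling twice.

The first use, in Section 3, estimates distances from a set of sources. A linear program chooses intermediate vertices whose distances are worth publishing. Its solution may be spread too thinly to be seen through noise. We therefore halve the domain repeatedly, which concentrates the solution, and publish a vertex only when its coordinate exceeds the noise. Section 4 turns this into a private way to assign vertices to nearby centers.

The second use, in Section 5, hashes vertices into samples of geometrically decreasing density and measures distances between sampled vertices. Each small cluster of the graph has its own privacy budget. When a cluster exhausts its budget, we raise the sampling rate near it. For any fixed shortest path, there is a round in which the rates near the path barely change. We show that the measurements of this round approximate the path within $1+O(\eta)$.

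### 1.2 Prior Work

**Purely additive error.** Besides the results in Table 1, polylogarithmic error is known on trees [Sea16], and separators give improved bounds on other graph classes [DFL+25, FLZ26]. Error $\tilde O(n^{1/4})$ is achievable when the paths are public [DGUW23]. Fan, Liu, and Zou [FLZ26] handle private paths by selecting edges that influence many queries. They also report an independent $n^{1/3+o(1)}$ bound by Deng. Section 3 shares the aim of locating bottlenecks, and its splitting of trees is related to Sealfon's tree algorithm.

**Mixed error.** The closest result is [GKMN22], later merged into [CGK+23], which privatizes the Thorup–Zwick distance oracle [TZ05]. The preprint [CZ24] proposes to run the tree algorithm on a tree cover. That algorithm needs a public tree, whereas a tree cover depends on the weights, so we do not list those bounds as established.

**Borrowed tools.** Joining sampled vertices, and exploiting rapid growth of balls when this is too expensive, comes from near-additive spanners and emulators [EP04, TZ06]. Exponential shifts are due to Miller, Peng, and Xu [MPX13]. Recovering an isolated identifier bit by bit is standard in $\ell_0$ sampling, as is repeated halving in graph sparsification. Algorithm 2 is a form of the sparse vector technique with local charging, in the spirit of [KMS21, CL23, DLL23]. We prove the version we need.

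### 1.3 Open Problems

**Dependence on $\eta$.** Can the additive error be $\mathrm{poly}(\log n,1/\eta)/\varepsilon$? Our argument uses $\Theta(\log\log n)$ distance scales separated by factors $\Theta(1/\eta)$.

**Directed graphs.** Sections 4 and 5 rely on the symmetry of distances. We do not know whether Theorem 1.2 holds for directed graphs.

## 2 Preliminaries and Notation

Logarithms are base two unless indicated. Put $\Lambda=\lceil c\log n\rceil$ for a sufficiently large constant $c$. "With high probability" means with failure probability $1/\mathrm{poly}(n)$, where the degree grows with $c$. We count arithmetic operations and draws from standard continuous distributions at unit cost. Polynomial time allows a polynomial dependence on $\log(1/\varepsilon)$ and on the length of the input.

### 2.1 Graphs

We write $w(P)$ for the weight of a path $P$, and $\mathrm{Ball}(v,r)=\{u:d(u,v)\le r\}$. For $X\subseteq V$, let $d_X$ be the distance in the induced subgraph $G[X]$. Sections 3–5 do not require connectivity.

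### 2.2 Differential Privacy

**Definition 2.1 ([DMNS06]).** An algorithm $\mathcal M$ is $\varepsilon$-DP if $\Pr[\mathcal M(w)\in O]\le e^\varepsilon\Pr[\mathcal M(w')\in O]$ for all neighbors $w,w'$ and all measurable sets $O$.

Privacy parameters add under adaptive composition and are unaffected by post-processing. Adding independent $\mathrm{Lap}(1/\varepsilon)$ noise to each weight is $\varepsilon$-DP. We call a quantity *public* if it is a function of earlier private outputs and of randomness independent of the data.

**Lemma 2.2 (Exponential Mechanism [MT07]).** Suppose $|\psi_w(y)-\psi_{w'}(y)|\le\varepsilon/2$ for all $y$ and all neighbors $w,w'$. Then sampling from the density proportional to $e^{\psi_w(y)}$ is $\varepsilon$-DP.

### 2.3 Other Preliminaries

**Lemma 2.3 (Chernoff Bound).** If $X$ is a sum of independent variables in $[0,a]$ and $\mathbb E X\le\mu$, then $\Pr[X>(1+\zeta)\mu]\le e^{-\zeta^2\mu/(3a)}$ for $0<\zeta\le1$.

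**Lemma 2.4 (Log-Concave Sampling [AK91, LV07]).** Let $\psi$ be a concave $a$-Lipschitz function on $[0,s]^N$, given by an evaluation oracle. One can sample within total variation distance $\delta$ of the density proportional to $e^\psi$ in time $\mathrm{poly}(N,as,\log(1/\delta))$.

## 3 Distances from a Set via Repeated Halving

Fix public offsets $\ell_0:V\to[0,k]$ and a precision $\xi\in[\Lambda^{-2},1]$. In this section we estimate
$$f(v)=\min_{u\in V}\big(\ell_0(u)+d(u,v)\big)$$
to within $\xi k$.

We maintain public upper bounds $\ell\ge f$, called labels. The obstacle is that one edge can lie on the paths to many vertices. We reduce this number by a factor of two at a time, by improving the labels of vertices where many paths branch.

Let $K=\lceil4\Lambda^3/\xi\rceil$ and $\Delta=k/K$. A *candidate* is a pair $i=(c,\lambda)\in V\times\{0,\Delta,\dots,K\Delta\}$, representing the claim $f(c)\le\lambda$. The public state consists of the labels $\ell$, targets $\theta:V\to(-\infty,k]$, an integer $h\ge1$, and a set $\mathcal A$ of candidates.

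Regard each edge as two opposite arcs. A *plan* assigns nonnegative amounts to simple paths, possibly without arcs, of three kinds.

- A *direct* path $P$ from $u$ to $v$ earns $\theta(v)-\ell(u)-w(P)$ per unit.
- An *outgoing* path $P$ of $i=(c,\lambda)\in\mathcal A$ goes from $c$ to some $v$ and earns $\theta(v)-\lambda-w(P)$ per unit. The total amount $x_i$ of these paths is the *load* of $i$.
- The *incoming* paths of $i$ end at $c$ and also have total amount $x_i$. Such a path $P$ from $u$ has cost $\ell(u)+w(P)$ per unit. If their total cost is $C_i$, the plan pays the penalty $K(C_i-\lambda x_i)_+$.

The value of a plan is its earnings minus its penalties. A plan must satisfy three constraints.

- **(P1)** The direct and outgoing paths ending at any vertex have total amount at most $1$.
- **(P2)** Each arc carries at most $h-1$ units of direct and outgoing paths, and at most $2h$ units of incoming paths.
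- **(P3)** The outgoing paths of $i$ ending at any one vertex have total amount at most $x_i/h$.

For $y\in\mathbb R_{\ge0}^{\mathcal A}$, let $\Phi_w(y)$ be the largest value of a plan with loads $x\le y$. This function is concave and nondecreasing, with values in $[0,nk]$. Let $\mathrm{OPT}$ be the largest value when the loads are unrestricted.

> **Algorithm 1: Halving Estimator**
>
> **Input:** Offsets $\ell_0$ and parameters $k,\xi,\varepsilon$.
>
> Set $\ell\gets\ell_0$, $M=3\Lambda^2\Delta$, and $\varepsilon_1=\varepsilon/(2\Lambda^3)$. In each epoch $t=1,\dots,\Lambda$, set $\theta\gets\ell-tM$ and do the following for $h=2^{\lceil\log n\rceil},\dots,4,2,1$.
>
> 1. Let $\mathcal A$ contain all candidates. Increase every target by $\Delta$.
> 2. Repeat $\Lambda$ times:
>    - (a) Increase every target by $\Delta$. With $a=\varepsilon_1/(12hK)$, sample $y\in\mathbb R_{\ge0}^{\mathcal A}$ from the density proportional to $\exp\big(a(\Phi_w(y)-\Delta\|y\|_1)\big)$.
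>    - (b) *Accept* each $i=(c,\lambda)$ with $y_i>h/\Lambda^5$: set $\ell(c)\gets\min(\ell(c),\lambda+\Delta)$ and remove $i$ from $\mathcal A$. Then increase every target by $\Delta$.
>    - (c) Delete each remaining candidate independently with probability $1/2$.
> 3. Set $\mathcal A\gets\emptyset$.
>
> **Output:** The labels $\ell$ after the last epoch.

The targets increase by at most $M$ during an epoch, so they never exceed $k$.

**Theorem 3.1.** Suppose $k\ge\Lambda^{16}/(\xi^2\varepsilon)$. Algorithm 1 has a polynomial-time $\varepsilon$-DP implementation. With high probability, its output satisfies $f\le\ell\le f+\xi k$.

We first analyze the algorithm with exact sampling. Call $(c,\lambda)$ *false* if $\lambda+\Delta<f(c)$. The *ideal process* is Algorithm 1 with the label updates of false candidates skipped. It always has $\ell\ge f$. The next three lemmas concern this process.

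**Lemma 3.2.** With high probability no false candidate is accepted. Hence the ideal process agrees with Algorithm 1 with high probability.

*Proof.* Each incoming path of a false candidate costs at least $f(c)>\lambda+\Delta$ per unit. Its penalty is therefore at least $K\Delta x_i=kx_i$, which bounds its earnings. Removing its paths cannot hurt a plan, so $\Phi_w$ does not depend on $y_i$. It follows that $y_i$ is exponential with rate $a\Delta$. The probability of acceptance is
$$\exp(-a\Delta h/\Lambda^5)=\exp\!\big(-\varepsilon k/(24K^2\Lambda^8)\big)\le e^{-\Lambda}.$$
Take a union bound over all candidates and iterations. ∎

**Lemma 3.3.** Suppose that, before Step 1, some collection of direct paths satisfies (P1), puts at most $2h$ units on each arc, and has value $W$. Then $\mathrm{OPT}\ge W$ after Step 1.

*Proof.* Sum the paths into a flow $F$, with supply $s(u)$ at each vertex $u$ and demand $x(v)\le1$ at each vertex $v$. Cancel all directed cycles, which cannot decrease the value.

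Independently, each vertex $u$ with positive inflow or supply chooses an entering arc $e$ as its parent arc, or chooses to be a root. The probabilities are proportional to $F(e)$ and $s(u)$, respectively. This gives a forest. Make each $v$ *active* independently with probability $x(v)$, and give it the path from its root.

By induction in reverse topological order, the expected number of these paths through $e$ is $F(e)$, and the expected number starting at $u$ is $s(u)$. Their expected value is thus at least $W$. Deactivate the vertices whose paths earn a negative amount.

Now process the forest from the leaves up. Whenever the subtree of a vertex $c$ has at least $h$ unassigned active vertices, assign all of them to $(c,\lambda)$. Here $\lambda$ is the root's label plus the weight of the path from the root to $c$, rounded up to a multiple of $\Delta$. We have $\lambda\le k$ because these vertices have nonnegative earnings. Split their paths at $c$ into incoming and outgoing paths. Vertices that are never assigned keep their direct paths.

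At most $h-1$ direct or outgoing paths use each arc. Constraint (P1) holds, and so does (P3), since every used candidate has load at least $h$. There are no penalties, and the increase of the targets pays for rounding $\lambda$.

Finally, average over all the random choices. These properties are preserved, and the incoming amount on $e$ becomes at most $F(e)\le2h$. The average is a plan of value at least $W$. ∎

**Lemma 3.4.** Let $\zeta=1/(4\Lambda^2)$. Given the state before an iteration of Step 2, the expected value of $\mathrm{OPT}$ after it is at least $1-2\zeta$ times the value before it.

*Proof.* Consider first Step (a). Let $x^*$ be the loads of a plan that was optimal before the iteration, and let $W$ be its value. After the targets increase, $\Phi_w(x^*)\ge W+\Delta\|x^*\|_1$. Translation by $x^*$ maps the orthant into itself, so
$$\mathbb E\exp\Big(a\big(\Phi_w(y+x^*)-\Phi_w(y)-\Delta\|x^*\|_1\big)\Big)\le1 .$$
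Jensen's inequality and monotonicity give $\mathbb E\,\Phi_w(y)\ge\Phi_w(x^*)-\Delta\|x^*\|_1\ge W$.

Fix $y$ and a plan attaining $\Phi_w(y)$ that uses no false candidate. In Step (b), make the outgoing paths of accepted candidates direct, and discard their incoming paths. With the new labels and targets, the value does not decrease.

Divide this plan into *parts*, one for each direct path and one for each remaining candidate with all of its paths. Discard the parts of negative value. After Step (c), drop the parts of deleted candidates and double those of surviving candidates. This preserves (P3).

Each remaining candidate had load at most $h/\Lambda^5$. By (P3), it contributed at most $\Lambda^{-5}$ to any constraint (P1). It contributed at most a $2\Lambda^{-5}$ fraction of any nonzero capacity in (P2), and nothing to a zero capacity. Even conditioned on the survival of one given candidate, Lemma 2.3 shows that a constraint is exceeded by more than a factor $1+\zeta$ with probability $e^{-\Omega(\zeta^2\Lambda^5)}=e^{-\Omega(\Lambda)}$. The probability that this happens for some constraint is at most $\zeta$.

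If it happens, use the empty plan. Otherwise divide all amounts by $1+\zeta$. In expectation, each part retains at least a fraction $(1-\zeta)/(1+\zeta)\ge1-2\zeta$ of its value. ∎

*Proof of Theorem 3.1.*

**Privacy.** The feasible plans do not depend on $w$. By (P2), the value of a plan changes by at most $2(h-1)+4hK\le6hK$ between neighbors. Each sample is therefore $\varepsilon_1$-DP by Lemma 2.2. There are at most $\Lambda^3$ samples, for a total of $\varepsilon/2$.

**Error.** Work in the ideal process, and define
$$\Psi(\ell,\mu)=\sum_v\big(\ell(v)-\mu-f(v)\big)_+ .$$
Let $\ell$ and $\ell'$ be the labels before and after epoch $t$, and put $\mu=(t-1)M$. At the start of the epoch, shortest paths give a collection of direct paths with at most $n$ units on each arc and with value
$$W_0=\Psi(\ell,\mu+M)\ge\Psi(\ell',\mu+M).$$

Apply Lemmas 3.3 and 3.4 for each $h$ in turn. A plan after Step 3 has only direct paths, with at most $h-1$ units per arc, so Lemma 3.3 applies to it at the next value of $h$. Step 3 loses at most $nk$, and only if a candidate survives $\Lambda$ halvings. That has probability at most $n(K+1)2^{-\Lambda}$. Since $(1-2\zeta)^{\Lambda^2}\ge1/2$, the final optimum $W_1$ satisfies
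$$\mathbb EW_1\ge W_0/2-k2^{-\Lambda/2}.$$

At the end of the epoch, $h=1$ and $\mathcal A=\emptyset$, so no path has an arc. Using $f\le\ell'\le\ell$ term by term,
$$W_1\le\sum_v\big(\ell(v)-\mu-\ell'(v)\big)_+\le\Psi(\ell,\mu)-\Psi(\ell',\mu)\le\Psi(\ell,\mu)-\Psi(\ell',\mu+M).$$
Combining the last three displays gives
$$\mathbb E\,\Psi(\ell',\mu+M)\le\tfrac23\big(\Psi(\ell,\mu)+k2^{-\Lambda/2}\big).$$

Initially $\Psi\le nk$. By Markov's inequality, the final labels have $\Psi(\ell,\Lambda M)\le\Delta$ with high probability. Then $\ell-f\le\Lambda M+\Delta\le\xi k$. Lemma 3.2 transfers this to Algorithm 1.

**Running time.** Decrease $\varepsilon$ if necessary so that $k=\Lambda^{16}/(\xi^2\varepsilon)$. Then $ak$ and $1/(a\Delta)$ are at most polynomial in $n$. We can evaluate $\Phi_w$ by a linear program with one flow for the direct paths and two flows for each candidate.

In each coordinate, $\Phi_w$ is $k$-Lipschitz, as one sees by scaling down that candidate's paths. It is also constant in $y_i$ for $y_i\ge n$, so $\Pr[y_i>n+s]\le e^{-a\Delta s}$. We may therefore restrict to a cube and use Lemma 2.4 to sample within total variation distance $\delta$ in time polynomial in the input size and $\log(1/\delta)$.

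Only the accepted set is used later. To keep pure privacy, we use the standard step of replacing it, with probability $2^{-\Lambda}$, by a uniformly random subset of $\mathcal A$. Every outcome then has probability at least $2^{-\Lambda-|\mathcal A|}$. For $\delta=\varepsilon_12^{-\Lambda-|\mathcal A|}/4$, approximate sampling changes each probability by a factor $1\pm\varepsilon_1/4$. Each iteration is thus $2\varepsilon_1$-DP, and the added failure probability is $O(\Lambda^32^{-\Lambda})$. ∎

## 4 Nearby Centers via Exponential Shifts

Theorem 3.1 estimates the distance to a set of sources. We also need to name a nearby source, and to name the same one for vertices that are very close together.

**Theorem 4.1.** Let $S\subseteq V$ be public and let $k\ge\Lambda^{21}/\varepsilon$. A polynomial-time $\varepsilon$-DP algorithm outputs $\Lambda$ partial maps $p:V\to S$ that satisfy the following with high probability.

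1. Whenever $p(v)$ is defined, $d(v,p(v))\le3k$.
2. For every $v$ with $d(v,S)\le k$, some map is defined and constant on $\mathrm{Ball}(v,k/(10\Lambda))$.

*Proof.* We construct the maps independently. Let $a=k/(10\Lambda)$. For each $u\in S$, draw an exponential variable $z_u$ of mean $k/\Lambda$, and set
$$F_u(v)=(k-z_u)_++d(u,v).$$
With high probability every $z_u$ is at most $k$.

Identify vertices with strings of $\lceil\log n\rceil$ bits. For each position $j$ and bit $x$, give offset $(k-z_u)_+$ to each $u\in S$ with $u_j=x$, and offset $3k$ to every other vertex. Apply Theorem 3.1 with $3k$ in place of $k$, precision $1/(30\Lambda)$, and privacy parameter $\varepsilon/\Lambda^2$. We obtain estimates $f_{j,x}\le\hat f_{j,x}\le f_{j,x}+a$ of
$$f_{j,x}(v)=\min\Big(3k,\ \min_{u\in S,\,u_j=x}F_u(v)\Big).$$
Set $p(v)=u$ if $u\in S$ and $\hat f_{j,u_j}(v)+a<\hat f_{j,1-u_j}(v)$ for all $j$. There are at most $\Lambda^2$ calls over all the maps, which gives the privacy and time bounds.

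If $p(v)=u$, then $f_{j,u_j}(v)<f_{j,1-u_j}(v)\le3k$ for every $j$. Any source $u'$ minimizing $F_{u'}(v)$ therefore agrees with $u$ in every bit. So $d(u,v)\le F_u(v)<3k$, proving the first claim.

Now fix $v$ with $d(v,S)\le k$, and consider the values $d(u,v)-z_u$. Condition on all shifts except $z_u$. By memorylessness, the probability that $u$ is the minimizer with margin $5a$ is at least $e^{-5a\Lambda/k}>1/2$ times the probability that it is the minimizer. Summing over $u$, some source has this margin with probability at least $1/2$.

In that case, at each $v'\in\mathrm{Ball}(v,a)$ the same source $u$ has margin $3a$, and $F_u(v')+3a\le3k$. Hence $p(v')=u$. The second claim follows from the $\Lambda$ repetitions and a union bound over $v$. ∎

## 5 All-Pairs Distances via Adaptive Sampling

We now handle all pairs at distance at most a given $D$, assuming that individual edges are short. Fix $\eta\le1/4$ and set
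$$R=2^{51}\lceil1/\eta\rceil,\qquad J=\lceil2^{20}\log\Lambda\rceil+2\cdot43^2,\qquad L=R^J,\qquad b=D/L .$$
Thus $L=(\log n)^{O(\log(1/\eta))}$. The remaining parameters are
$$H=L\Lambda^2,\qquad T=2L\Lambda,\qquad Q=16\Lambda^5HJT,\qquad \varepsilon_0=\frac{\varepsilon}{3TJ\Lambda^3},\qquad \sigma=\frac{5Q\Lambda}{\varepsilon_0}.$$

The algorithm *publishes* upper bounds on distances. Throughout, $U$ denotes the shortest-path distance in the graph formed by the bounds published so far.

The algorithm also keeps a public family of vertex sets, called *clusters*. A *link* is a triple $(X,x,y)$, where $X$ is a cluster and $x,y$ are connected in $G[X]$. A *route* from $u$ to $v$ is a sequence of $p\le H$ links $(X_i,x_i,y_i)$. If these links are given lengths $\lambda_i$, the route has length
$$U(u,x_1)+\lambda_1+U(y_1,x_2)+\dots+\lambda_p+U(y_p,v).$$
The empty route has length $U(u,v)$.

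Finally, a public measure $\nu$ on the vertices sets the sampling rates. The sample $S_\alpha$ will meet every relevant ball of mass at least $2^\alpha$. A pass joins $S_\alpha$ to $S_{\alpha'}$, using a guess $2^\gamma$ for the mass of the surrounding region.

> **Algorithm 2: One Pass**
>
> **Input:** A height $j$ and integers $\alpha,\alpha'\le\gamma$.
>
> 1. Mark every cluster $X$ as open, and draw $Z_X\sim\mathrm{Lap}(\sigma)$.
> 2. Go through the pairs $(u,v)\in S_\alpha\times S_{\alpha'}$ in a fixed order. Skip a pair if $4\Lambda2^{\gamma-\alpha'}$ pairs with first vertex $u$ have already succeeded in this pass. Otherwise:
>    - (a) Give each link $(X,x,y)$ of an open cluster the length $\big(d_X(x,y)+Z_X+Y+2\Lambda\sigma\big)_+$, with a fresh $Y\sim\mathrm{Lap}(\sigma)$ for each link.
>    - (b) Find a shortest route from $u$ to $v$ using these links, breaking ties lexicographically.
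>    - (c) If its length is at most $4bR^j$, the pair *succeeds*. Reveal the route and publish its length as a bound for $(u,v)$.
>    - (d) Close each open cluster whose links have appeared at least $Q$ times in the routes revealed in this pass. Add $2^{\alpha+\alpha'-\gamma+1}$ to $\nu$ at the center of each newly closed cluster.

> **Algorithm 3: Estimator for One Distance Scale**
>
> **Input:** Parameters $D,\eta,\varepsilon$. Every call to Theorem 4.1 uses privacy parameter $\varepsilon_0$.
>
> 1. Apply Theorem 4.1 with $S=V$ and $k=b/3$. Each nonempty set $p^{-1}(u)$ is a cluster with *center* $u$. Set $\nu(v)=1$ for all $v$.
> 2. Repeat for $T$ rounds:
>    - (a) Draw independent uniform hash values $\chi(v)\in[0,1]$. For each integer $0\le\alpha<\Lambda$ with $2^\alpha\le\nu(V)$, set $S_\alpha=\{v:\chi(v)\le\Lambda\nu(v)/2^\alpha\}$.
>    - (b) For each such $\alpha$ and each $0\le i<J$, apply Theorem 4.1 with $S_\alpha$ and $k=12bR^i$. Publish the bound $36bR^i$ for every resulting pair $(v,p(v))$.
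>    - (c) For $j=1,\dots,J$ in order, run Algorithm 2 for every triple of indices from (a) with $\alpha,\alpha'\le\gamma$.
>
> **Output:** $U$.

**Theorem 5.1.** Suppose that
$$L\le n\qquad\text{and}\qquad b\ge\max\big(3\Lambda^{21}/\varepsilon_0,\ 4\Lambda^3\sigma/\eta\big).\tag{1}$$
Then Algorithm 3 is $\varepsilon$-DP and runs in polynomial time. If every edge has weight at most $\eta b/(60\Lambda)$, then with high probability $U\ge d$, and $U(s,t)\le(1+4\eta)D$ whenever $d(s,t)\le D$.

We start with the privacy of a pass. A pass may publish polynomially many lengths, but each cluster pays only for the revealed routes that use it.

**Lemma 5.2.** Algorithm 2 is $\varepsilon_0$-DP.

*Proof.* Fix neighbors $w,w'$, and let $\delta_X$ be the $\ell_1$ norm of $w-w'$ on the edges of $G[X]$. Each vertex lies in at most $\Lambda$ clusters, so $\sum_X\delta_X\le\Lambda$. Writing $d'_X$ for distances under $w'$, every link satisfies $|d_X(x,y)-d'_X(x,y)|\le\delta_X$.

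Draw all the noise in advance, including one variable $Y$ for every pair and every link. Fix the discrete part $\pi$ of a transcript, namely the successful pairs and their routes. Translate the noise as follows.

- Add $\delta_X$ to each $Z_X$.
- For each successful pair and each link $(X,x,y)$ in its route, add $d_X(x,y)-d'_X(x,y)-\delta_X$ to the corresponding $Y$.

Take any noise vector that produces $\pi$ on $w$, and run the algorithm on $w'$ with the translated noise. For a successful pair, the links of its route keep their lengths. No other link becomes shorter. By induction over the pairs, failed pairs still fail, and successful pairs select the same routes with the same lengths. The whole transcript is unchanged.

The links of a cluster appear at most $Q+H\le2Q$ times in revealed routes. The translation therefore has $\ell_1$ norm at most $(1+4Q)\Lambda\le\varepsilon_0\sigma$, and it changes the density of the noise by a factor of at most $e^{\varepsilon_0}$. It depends only on $\pi,w,w'$. This proves the privacy inequality for every set of transcripts with discrete part $\pi$. Sum over $\pi$. ∎

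**Lemma 5.3.** With high probability, all calls to Theorem 4.1 succeed and the following hold.

1. Every link $(X,x,y)$ receives a length in $[d_X(x,y),\,d_X(x,y)+4\Lambda\sigma]$. In particular, $U\ge d$ at all times.
2. Consider any round and any of its indices $\alpha$, with $\nu$ taken at the start of the round. Let $W$ be $V$ or a set $\mathrm{Ball}(x,10bR^j)$ with $0\le j\le J$. If $\nu(W)\ge2^\alpha$, then $1\le|W\cap S_\alpha|\le2\Lambda\nu(W)/2^\alpha$.
3. At all times, $\nu(V)\le3n$.

*Proof.* There are polynomially many Laplace variables, and each exceeds $\Lambda\sigma$ in absolute value with probability $e^{-\Lambda}$. This gives the first claim.

For the second, condition on the past. The sample misses $W$ with probability at most $e^{-\Lambda}$. The upper bound fails with probability at most $e^{-\Lambda/3}$ by Lemma 2.3. A union bound finishes this claim.

For the third, a pass reveals at most $|S_\alpha|\cdot4\Lambda2^{\gamma-\alpha'}H$ links, and closing a cluster takes $Q$ of them. The mass added in the pass is thus at most
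$$\frac{2\Lambda\nu(V)}{2^\alpha}\cdot\frac{4\Lambda2^{\gamma-\alpha'}H}{Q}\cdot2^{\alpha+\alpha'-\gamma+1}=\frac{\nu(V)}{\Lambda^3JT}.$$
A round has at most $\Lambda^3J$ passes. Hence the total mass never exceeds $n(1+1/T)^T\le3n$. ∎

From now on we assume the events of Lemma 5.3 and the bound on edge weights in Theorem 5.1. The rest of the analysis is deterministic.

**Cells and blocks.** Fix a shortest path from $s$ to $t$ of weight at most $D=Lb$. For $p=1,\dots,L-1$, cut it at the last vertex whose distance from $s$ is at most $pb$. This gives $L$ consecutive *cells*, each of weight at most $(1+\eta)b$. Some may consist of a single vertex.

Make the cells the leaves of a complete $R$-ary tree. A node $B$ of height $j$ is a *block* of $R^j$ consecutive cells. Let $x_B$ be its first vertex, and define
$$N(B)=\mathrm{Ball}(x_B,10bR^j),\qquad g(B)=\lfloor\log\nu(N(B))\rfloor\in\{0,\dots,\Lambda-1\}.$$
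Every vertex of $B$ is within $2bR^j$ of $x_B$. If $A$ is a child of $B$, then $N(A)\subseteq N(B)$, and so $g(A)\le g(B)$.

There are at most $2L$ blocks, and their values $g(B)$ never decrease over time. Since $T=2L\Lambda$, there is a round during which none of these values changes. Fix such a *quiet round*. Let $U_0$ be the table after its Step (b), and let $U_j$ be the table after its passes of height $j$.

**Excess.** Let $I$ be an interval of cells and let $q$ be an integer, called the *floor*. Define $\mathrm{cost}_j(I,q)$ as the least total charge of a partition of $I$ into subintervals, with the following charges.

- Any subinterval with end vertices $x,y$ may be charged $U_j(x,y)/b$.
- A single cell $C$ with $g(C)\le q$ may instead be charged $1+2\eta$.

This cost is nonincreasing in $j$ and subadditive under concatenation of intervals. For a block $B$ of height $j$, define its *excess* as
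$$\mathrm{ex}(B,q)=\mathrm{cost}_j(B,q)/R^j-(1+2\eta).$$

**Lemma 5.4.** Let $B$ be a block, and let averages run over its descendants $A$ at a fixed depth $z\ge1$ below it.

1. If $g(B)\le q$, then $\mathrm{ex}(B,q)\le0$.
2. $\mathrm{ex}(B,q)\le\operatorname{avg}_A\mathrm{ex}(A,q)$.
3. Choose descendants $A^-,A^+$ at depth $z$, with $A^-$ equal to or before $A^+$, and put $\tau=g(A^-)+g(A^+)-g(B)$. Let $q_A=\max(q,\tau)$ for the blocks $A$ from $A^-$ through $A^+$, and let $q_A=q$ for the others. If $\mathrm{ex}(A,q_A)\le1$ for all $A$, then
$$\mathrm{ex}(B,q)\le144R^{-z}+\operatorname{avg}_A\mathrm{ex}(A,q_A).\tag{2}$$

*Proof.* For the first claim, charge each cell $1+2\eta$. The second follows from subadditivity, and it implies the third when $\tau\le q$. So assume $\tau>q$.

Let $B$ have height $j$, and put $i=j-z$. Let $I$ be the interval from $A^-$ through $A^+$, with end vertices $x,y$. By hypothesis, $c:=\mathrm{cost}_{j-1}(I,\tau)\le3R^j$. It suffices to prove
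$$U_j(x,y)\le b\,(c+144R^i),\tag{3}$$
since we may then charge $I$ as one subinterval.

Set $\alpha=g(A^-)$, $\alpha'=g(A^+)$, and $\gamma=g(B)$. The sample $S_\alpha$ meets $N(A^-)$, so $d(x,S_\alpha)\le12bR^i$. Step (b) therefore provides $u\in S_\alpha$ with $U_0(x,u)\le36bR^i$. In the same way it provides $v\in S_{\alpha'}$ with $U_0(y,v)\le36bR^i$. Both $u$ and $v$ lie within $3bR^j$ of $x_B$. Consider the pair $(u,v)$ in the pass with input $(j,\alpha,\alpha',\gamma)$.

*The pair is not skipped.* Every earlier successful partner of $u$ is within $4bR^j$ of $u$, so it lies in $N(B)\cap S_{\alpha'}$. This set also contains $v$, and by Lemma 5.3 it has at most $4\Lambda2^{\gamma-\alpha'}$ elements.

*Every cluster meeting a cell $C$ with $g(C)\le\tau$ is open.* The center of such a cluster is within $3b$ of $x_C$, and hence lies in $N(C)$. Closing the cluster would add mass $2^{\tau+1}$ there and increase $g(C)$. This cannot happen in a quiet round.

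*There is a short route.* Take a cell $C$ with $g(C)\le\tau$, and cut it greedily into subpaths of weight at most $b/(30\Lambda)$. All but the last have weight at least $b/(60\Lambda)$, so there are at most $\Lambda^2$ of them. By Theorem 4.1, each lies inside a cluster, and that cluster is open. The cell can thus be crossed by at most $\Lambda^2$ links of total length at most
$$(1+\eta)b+4\Lambda^3\sigma\le(1+2\eta)b.$$
Follow the partition defining $c$, and attach $u$ and $v$ at its ends. By the triangle inequality for $U$, we get a route with at most $H$ links and length at most $b(c+72R^i)\le4bR^j$.

The pair therefore succeeds, and $U_j(u,v)\le b(c+72R^i)$. Adding the bounds for $(x,u)$ and $(v,y)$ gives (3). ∎

One choice of $A^-,A^+$ will be used repeatedly.

**Lemma 5.5.** Suppose $g(B)-q\le r$. Let $\delta>0$, and fix a depth $z\ge1$ below $B$. There are integer floors $q_A\ge q$ for the descendants at that depth such that

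- $g(A)-q_A\le2\delta$ whenever $g(A)\ge g(B)-\delta$,
- $g(A)-q_A\le\max(2\delta,r-\delta)$ for every $A$, and
- inequality (2) holds, provided that $\mathrm{ex}(A,q_A)\le1$ for all $A$.

*Proof.* Apply Lemma 5.4(3) to the first and last descendants with $g(A)\ge g(B)-\delta$. Then $\tau\ge g(B)-2\delta$, which handles the blocks from the first through the last. Every other block has $g(A)-q<r-\delta$. If there is no such descendant, use Lemma 5.4(2). ∎

With $\delta=r/3$ and $z=1$, this lemma shrinks the gap $g(B)-q$ by a constant factor at a cost of $144/R$. Simply repeating it would give excess $O(\log\log n)/R$. We would then need $R\ge\log\log n$, and $L=R^J$ would be superpolylogarithmic.

The next lemma avoids this loss. At each stage, either a constant fraction of the path is finished, or most of the path makes much faster progress at a much lower cost.

**Lemma 5.6.** Let $r=g(B)-q\ge1$, and let $m\ge43$ be an integer. If $B$ has height at least $2^{20}\log r+2m^2$, then
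$$\mathrm{ex}(B,q)\le\eta(1+2^{-m}).$$

*Proof.* We use induction on the height. Put $\delta=r(2/3)^{m/2}\le r/3$. For a descendant $A$ at depth $2m$ or $2m+1$ and an integer $q'$, we first show
$$g(A)-q'\le r-\delta\quad\Longrightarrow\quad\mathrm{ex}(A,q')\le\eta(1+2^{1-m}).\tag{4}$$
For a descendant at depth $2m$, we also show
$$g(A)-q'\le2\delta\quad\Longrightarrow\quad\mathrm{ex}(A,q')\le\eta(1+2^{-m-1}).\tag{5}$$

If $g(A)\le q'$, both follow from Lemma 5.4(1). Otherwise we apply the induction hypothesis to $A$ with a suitable parameter.

- For (4) with $m>43$, use $m-1$. This is allowed because $2m^2-(2m+1)\ge2(m-1)^2$.
- For (4) with $m=43$, use $m$. Here $2^{20}\log\frac r{r-\delta}\ge2^{20}\delta/r\ge2^7>2m+1$.
- For (5), use $m+1$. Here $2^{20}\log\frac{r}{2\delta}\ge2^{20}m/4\ge6m+2$, which pays for the $2m$ lost levels and for the increase of $2m^2$.

Call the descendants at depth $2m$ *atoms*. For an atom $A$ and $0\le i\le m$, let $A_i$ be its ancestor at depth $i$ below $B$, and put
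$$t_i(A)=g(A_i)-g(A).$$
These numbers are nonincreasing in $i$. Call $A$ *flat* if $t_m(A)\le\delta$.

*Case 1: at least nine tenths of the atoms are flat.* Descend to depth $m$ by Lemma 5.4(2). At each block there, apply Lemma 5.5 with $z=m$ and the above $\delta$. The flat atoms satisfy the hypothesis of (5), and all atoms satisfy that of (4). Thus
$$\mathrm{ex}(B,q)\le144R^{-m}+\eta\Big(1+\tfrac9{10}2^{-m-1}+\tfrac1{10}2^{1-m}\Big)\le\eta(1+2^{-m}).$$

*Case 2: more than one tenth of the atoms are not flat.* Apply Lemma 5.5 to an atom, with $z=1$ and with $r/3$ in place of $\delta$. Since $2r/3\le r-\delta$, implication (4) shows that every atom and every floor $q'\ge q$ satisfy
$$\mathrm{ex}(A,q')\le e^*:=144/R+\eta(1+2^{1-m})\le1 .$$

Divide the children of each block into $\Gamma=2^{17}$ consecutive groups of equal size. Choose $i\in\{0,\dots,m-1\}$ and a pair of group indices $a<a'$ uniformly at random. At every block of depth $i$, apply Lemma 5.4(3) with $z=1$, taking $A^-$ and $A^+$ to maximize $g$ in groups $a$ and $a'$. Use Lemma 5.4(2) at all other depths down to the atoms.

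Call an atom *finished* if $g(A)$ is at most the floor it receives. If a fraction $\varphi$ of the atoms are finished, then
$$\mathrm{ex}(B,q)\le144/R+(1-\varphi)e^*.\tag{6}$$
We will show that $\mathbb E\varphi\ge\kappa:=2^{-41}$.

Atoms with $g(A)\le q$ are always finished. Every other non-flat atom has $\delta<t_m\le\dots\le t_0<r$. Give such an atom the *pattern* $(c_0,\dots,c_m)$, where
$$c_i=\big\lfloor\log_{3/2}(r/t_i)\big\rfloor .$$
Then $0\le c_0\le\dots\le c_m<m/2$. There are at most $4^m$ patterns, and each has $c_i=c_{i+1}$ for more than $m/2$ indices $i$.

Consider the groups of children of $A_i$ that contain an atom with the same pattern as $A$. Call $A$ *extreme at $i$* if it lies in the first or the last of these groups.

Fix a pattern and a set $Z$ of indices, and choose a uniform atom by walking down from $B$. To have this pattern and be extreme at every $i\in Z$, the walk must enter one of two specified groups at each of those steps. This has probability at most $(2/\Gamma)^{|Z|}$. Hence the fraction of atoms that are extreme at $m/4$ or more indices is at most
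$$4^m\cdot2^m\cdot(2/\Gamma)^{m/4}=2^{-m}.$$

Every other atom $A$ with a pattern has at least $m/4$ indices $i$ at which it is not extreme and $c_i=c_{i+1}$. Fix such an $i$, and put $\rho=r(2/3)^{c_i}$. All atoms with this pattern have $t_i,t_{i+1}\in(2\rho/3,\rho]$. Below $A_i$, there is such an atom in an earlier group than $A$ and another in a later group. Their ancestors at depth $i+1$ have $g$-values greater than $g(A_i)-\rho/3$. If this index and these two groups are chosen, the floor of $A$ is at least
$$\tau>g(A_i)-2\rho/3>g(A_i)-t_i(A)=g(A).$$
So $A$ is finished with probability at least $1/(4\Gamma^2)$. Consequently,
$$\mathbb E\varphi\ge\frac{1/10-2^{-m}}{4\Gamma^2}\ge\kappa .$$

Fix a choice with $\varphi\ge\kappa$. We have $2^{1-m}\le\kappa/2$ and $288/R\le\kappa\eta/2$, so (6) gives
$$\mathrm{ex}(B,q)\le288/R+(1-\kappa)(1+\kappa/2)\eta\le\eta .\qquad∎$$

*Proof of Theorem 5.1.*

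**Privacy.** The weights are accessed only in calls to Theorem 4.1 and in passes. There are at most $1+T(J\Lambda+J\Lambda^3)\le3TJ\Lambda^3$ of these. Each is $\varepsilon_0$-DP, by Theorem 4.1 or Lemma 5.2.

**Error.** Lemma 5.3 gives $U\ge d$. For a pair with $d(s,t)\le D$, apply Lemma 5.6 to the root block with $q=-1$ and $m=43$. The height $J$ suffices because $r\le\Lambda$. The cost of the root is therefore at most $(1+4\eta)L$. No cell has $g(C)\le-1$, so every charge is an entry of $U_J/b$. The triangle inequality gives $U(s,t)\le(1+4\eta)D$. The events of Lemma 5.3 do not refer to $s$ or $t$, so this holds for all pairs at once.

**Running time.** All loop bounds are polynomial because $L\le n$. A shortest route with at most $H$ links can be found by dynamic programming. ∎

## 6 Arbitrary Weights via Subdivision

It remains to remove the assumption that edges are short and to combine the distance scales.

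*Proof of Theorem 1.2.* We obtain stretch $1+6\eta$ for $\eta\le1/4$, and the theorem follows by rescaling $\eta$. Define $\Lambda$ and $L$ for graphs with $n^5$ vertices.

First release $\tilde w_e=w_e+\mathrm{Lap}(2/\varepsilon)$ for every edge. With high probability all errors are at most $a=2\Lambda/\varepsilon$. Distances under the weights $(\tilde w_e+a)_+$ then form a table with error $(1,2na)$. If $L>n$, this table already meets the claimed bound. So assume $L\le n$, which implies $\eta\ge1/n$. The table has stretch $1+\eta$ on all distances above $D_{\max}=2na/\eta$.

Let $l_e=(\tilde w_e-a)_+$, and delete the edges with $l_e>D_{\max}$. Replace each other edge by a path consisting of

- $\lceil l_e/a\rceil$ edges with equal public weights summing to $l_e$, and
- one edge of weight $\min\big(2a,(w_e-l_e)_+\big)$.

Pad the graph with isolated vertices so that it has $n^5$ vertices. Given $\tilde w$, its topology is public, and neighboring inputs produce neighboring weights. Every edge has weight at most $2a$. When the noise is bounded by $a$, each replacement path has weight exactly $w_e$. Distances between original vertices then do not decrease, and those up to $D_{\max}$ are preserved.

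Put $\varepsilon'=\varepsilon\eta/(2\Lambda)$. Let $b_0$ be the least value that satisfies (1) for privacy parameter $\varepsilon'$ and has $2a\le\eta b_0/(60\Lambda)$. Then
$$D_0:=Lb_0=\frac{(L\Lambda/\eta)^{O(1)}}{\varepsilon}=\frac{(\log n)^{O(\log(1/\eta))}}{\varepsilon}.$$
Run Algorithm 3 with privacy parameter $\varepsilon'$ for $D=D_0(1+\eta)^i$, $i=0,1,\dots$, stopping after the first value that is at least $D_{\max}$. Output the entrywise minimum of these tables and the first table.

There are at most $\Lambda/\eta$ runs, so the whole algorithm is $\varepsilon$-DP and takes polynomial time. With high probability no table underestimates a distance. A pair with $d(s,t)\le D_{\max}$ has a scale $D$ with $d(s,t)\le D\le(1+\eta)d(s,t)+D_0$. By Theorem 5.1, its estimate is at most
$$(1+4\eta)D\le(1+6\eta)\,d(s,t)+2D_0.\qquad∎$$
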